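# On solvable points of genus one curves over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every curve of genus one over a totally real field of odd degree has a point over a solvable extension. The same holds over any totally real field if the $j$-invariant is not integral. The proof combines Kolyvagin classes over an order in a group algebra with a faithfulness theorem for Heegner points in anticyclotomic $\mathbb Z_p^d$-extensions.

## 1 Introduction

### 1.1 Solvable points on curves of genus one

A finite extension of fields is called *solvable* if its Galois closure has solvable Galois group. To ask whether a curve has a point over such an extension is to ask whether its equations have a solution in radicals. Pál [Pál04] proved that curves of genus 0, 2, 3 and 4 always have one, and he gave counterexamples over local fields in every genus at least 40.

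Genus one is harder, because a curve of genus one need not carry a divisor of small degree. Such a curve corresponds to a class in $H^1(F,E)$, where $E$ is its Jacobian, and it acquires a point exactly when this class becomes trivial. The expectation for number fields therefore reads as follows (cf. [ÇW08], [Woo15]).

**Conjecture 1.1.** *Let $E$ be an elliptic curve over a number field $F$. Every class in $H^1(F,E)$ restricts to zero over some solvable extension of $F$.*

We study this conjecture under the following assumption.

**Hypothesis 1.2.** The field $F$ is totally real, and at least one of the following holds.

(i) The degree $[F:\mathbb Q]$ is odd.

(ii) The invariant $j(E)$ is not an algebraic integer.

**Theorem 1.3.** *If $(F,E)$ satisfies Hypothesis 1.2, then Conjecture 1.1 holds for $(F,E)$.*

**Remark 1.4.**

(a) We do not assume that the curve has local points, or that $E$ is semistable or modular.

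(b) We do not prove Conjecture 1.1 in general. In particular, curves with integral $j$-invariant over totally real fields of even degree are not covered. If $E$ has good reduction everywhere over such a field, then all of its twists by ring class characters of CM extensions have root number $+1$, and the Heegner points that we use do not exist.

The closest earlier results are the following.

- Çiperiani and Wiles [ÇW08] proved the conjecture for locally trivial classes when $F=\mathbb Q$ and $E$ is semistable.
- Kim [Kim26] recently recovered part of their theorem, with more information on the extension, by way of Kolyvagin's conjecture.
- Pál [Pál12] treated classes of $p$-power order over complete discretely valued fields with perfect residue field of characteristic $p$.
- Clark [Cla06] showed that 'solvable' cannot be replaced by 'abelian'.

Our second result supplies the non-vanishing that Theorem 1.3 requires. Let $K/F$ be a CM extension and $\mathfrak p\mid p$ a prime of $F$. Let $K_\infty/K$ be the anticyclotomic $\mathbb Z_p^d$-extension attached to $\mathfrak p$, with Galois group $\Gamma$. A CM point $x$ of $\mathfrak p$-power conductor gives a Heegner point $y(x)\in E(K_\infty)$ (see §2.1).

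**Theorem 1.5.** *Assume Hypothesis 2.1 below and fix an integer $n_0$. The points $y(x)$, for $x$ of conductor $\mathfrak p^n$ with $n\ge n_0$, generate a faithful $\mathbb Z_p[[\Gamma]]$-submodule of $E(K_\infty)\otimes\mathbb Q_p$.*

For $d=1$ this is immediate from the theorem of Cornut and Vatsal [CV07]. For $d>1$ their theorem gives one non-vanishing character of each large conductor, and these characters could a priori all lie on a hypersurface.

Theorem 1.3 has the following consequences.

**Corollary 1.6.** *Let $F$ be a totally real field of odd degree.*

*(a) Every smooth projective curve of genus one over $F$ has a solvable point.*

*(b) If an irreducible variety over $F$ has a morphism to a projective space whose generic fibre is a smooth projective curve of genus one, then its solvable points are Zariski dense.*

Claim (b) follows by applying (a) to the smooth fibres over $F$-points, since an elliptic curve has infinitely many points over quadratic extensions.

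### 1.2 Overview of proof strategy

After a solvable base change, the class to be killed comes from some $s\in H^1(K,E[p^k])$ that is unramified everywhere and trivial at the bad places. We then follow the plan of Çiperiani and Wiles. We relax a Selmer group at auxiliary primes until it is free, and we fill it with Kolyvagin's classes [Kol90] attached to at most two primes. These classes die over ring class fields by construction.

The Heegner point in $E(K)$ may be torsion, so this cannot be done for $E$ itself. In [ÇW08] one passes to a limit over a $\mathbb Z_p$-extension, and the argument depends on the reduction of $E$ at $p$.

We instead use Theorem 1.5 to find a single abelian variety $A$ that contains $E[p^k]$ and on each factor of which the Heegner point is non-trivial. Since $s$ is trivial at the bad places, it is a Selmer class for $A$. The remaining argument only has to be correct up to a bounded index, and it needs no local analysis at $p$.

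Theorem 1.5 is proved in §2. We use the André–Oort conjecture in the manner introduced by Cornut [Cor02], together with a theorem of Monsky and a generic choice of Galois elements. The modularity of $E$ is dealt with in Appendix A.

### 1.3 General notation

*Algebra.* For a finite abelian group $G$, we write $\iota$ for the involution of $\mathbb Z_p[G]$ that inverts group elements. Characters of $p$-groups take values in $\overline{\mathbb Q}_p$, and a subscript $\chi$ denotes the $\chi$-component.

*Fields.* The absolute Galois group of a field $k$ is $\mathcal G_k$. A hat denotes the tensor product with $\widehat{\mathbb Z}$. Towers and composita of solvable extensions are solvable.

*Elliptic curves.* We write $\mathfrak n$ for the conductor of $E$ and $a_{\mathfrak l}$ for the trace of Frobenius at a prime $\mathfrak l\nmid\mathfrak n$. We set $T=T_pE$.

## 2 Heegner points in anticyclotomic extensions

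In this section we recall the properties of CM points that we need and prove Theorem 1.5.

### 2.1 Shimura curves and CM points

**Hypothesis 2.1.** The curve $E$ is defined over a totally real field $F$ and has no complex multiplication. The extension $K/F$ is quadratic and totally imaginary, and $\mathfrak p\mid p$ is a prime of $F$. There is a coprime factorisation $\mathfrak n=\mathfrak n^+\mathfrak n^-$ with the following properties.

(i) Every prime dividing $\mathfrak p\mathfrak n^+$ splits in $K$.

(ii) If $[F:\mathbb Q]$ is odd, then $\mathfrak n^-=1$. Otherwise $\mathfrak n^-$ is a prime that is inert in $K$.

Let $B$ be the quaternion algebra over $F$ that is ramified at $\mathfrak n^-$ and at all but one of the infinite places. Let $\mathcal R\subset B$ be an Eichler order of level $\mathfrak n^+$. We write $X/F$ for the Shimura curve with
$$X(\mathbb C)=B^\times\backslash(\mathbb C\setminus\mathbb R)\times\widehat B^\times/\widehat F^\times\widehat{\mathcal R}^\times ,$$
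with the cusps added if $F=\mathbb Q$.

By Theorem A.1, the Jacquet–Langlands correspondence and Faltings's isogeny theorem, $E$ is a quotient of the Jacobian of $X$. A multiple of the Hodge class then gives an $F$-morphism $\varphi\colon X\to E$ with $\varphi(T_{\mathfrak l}x)=a_{\mathfrak l}\varphi(x)$ for $\mathfrak l\nmid \mathfrak n$ (see [Zha01] and [Nek07, §1]).

Fix an embedding $K\subset B$, and let $z_0$ be the fixed point of $K^\times$ in the upper half-plane. A *CM point* is a point $x=[z_0,b]$. Its *conductor* $\mathfrak c$ is defined by
$$K\cap b\widehat{\mathcal R}b^{-1}=\mathcal O_{\mathfrak c}:=\mathcal O_F+\mathfrak c\mathcal O_K .$$
By Shimura's reciprocity law, $K(x)$ is the ring class field $K[\mathfrak c]$ attached to $K^\times\widehat F^\times\widehat{\mathcal O}_{\mathfrak c}^\times$. Complex conjugation acts on $\mathrm{Gal}(K[\mathfrak c]/K)$ by inversion. Inert primes that do not divide $\mathfrak c$ split completely in $K[\mathfrak c]/K$.

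We fix a decomposition $\mathrm{Gal}(K[\mathfrak p^\infty]/K)=\Delta\times\Gamma$ with $\Delta$ finite and $\Gamma\cong\mathbb Z_p^d$, where $d=[F_{\mathfrak p}:\mathbb Q_p]$. Let $K_\infty$ be the fixed field of $\Delta$. For $x$ of $\mathfrak p$-power conductor we set
$$y(x)=\sum_{\delta\in\Delta}\varphi(\delta x)\in E(K_\infty).$$

**Theorem 2.2** (Cornut–Vatsal [CV07, Thm. 4.1], with trivial character on $\Delta$). *For every large enough $n$ there are a CM point $x$ of conductor $\mathfrak p^n$ and a finite order character $\chi$ of $\Gamma$ such that $y(x)_\chi\ne0$ and $\chi$ does not factor through $\mathrm{Gal}(K[\mathfrak p^{n-1}]/K)$.*

If $\alpha\in K^\times\cap\widehat F^\times\widehat{\mathcal O}_{\mathfrak p^n}^\times$, then $\alpha/\bar\alpha$ is a root of unity congruent to 1 modulo $\mathfrak p^n$. We may therefore fix $n_0$ such that this intersection is $F^\times$ for $n\ge n_0$. We call CM points of conductor $\mathfrak p^n$ with $n\ge n_0$ *admissible*.

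Let $n\geq n_0$, and let $\mathfrak m$ be a squarefree product of inert primes that do not divide $p\mathfrak n$. Then
$$\mathrm{Gal}(K[\mathfrak p^n\mathfrak m]/K[\mathfrak p^n])=\prod_{\mathfrak l\mid\mathfrak m}G_{\mathfrak l},$$
where $G_{\mathfrak l}$ is the inertia group at $\mathfrak l$ and is cyclic of order $N\mathfrak l+1$.

**Proposition 2.3** ([Nek07, §4]). *Let $x$ be admissible of conductor $\mathfrak p^n$. After discarding finitely many inert primes, there are CM points $x(\mathfrak m)$ of conductor $\mathfrak p^n\mathfrak m$, with $x(1)=x$, that satisfy the following for $\mathfrak l\nmid\mathfrak m$.*

*(a) $\sum_{\sigma\in G_{\mathfrak l}}\sigma\varphi(x(\mathfrak m\mathfrak l))=a_{\mathfrak l}\,\varphi(x(\mathfrak m))$.*

*(b) At every place above $\mathfrak l$, the reduction of $\varphi(x(\mathfrak m\mathfrak l))$ is the image of the reduction of $\varphi(x(\mathfrak m))$ under the $N\mathfrak l$-power Frobenius.*

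### 2.2 The proof of Theorem 1.5

We use two further results.

- **Monsky's theorem** [Mon81, §2]. If $f\in\mathbb Z_p[[\Gamma]]$ is non-zero, then there are $\gamma_1,\dots,\gamma_r\in\Gamma\setminus\{1\}$ such that every finite order character $\chi$ with $\chi(f)=0$ is trivial on some $\gamma_i$.
- **The André–Oort conjecture** ([Tsi18], [PST21]). The irreducible components of the Zariski closure of a set of CM points in $X^m$ are special subvarieties.

Up to the order of the coordinates, a special subvariety of $X^m$ is a product of points and of special curves on which no coordinate is constant. This follows from Goursat's lemma, because $\mathrm{Res}_{F/\mathbb Q}(B^\times/F^\times)$ is $\mathbb Q$-simple (cf. [Edi05, §2]). The surface $X^2$ contains only countably many special curves.

Suppose that $f\neq0$ annihilates the module in Theorem 1.5, and choose $\gamma_1,\dots,\gamma_r$ by Monsky's theorem. For $u\in\mathbb Z_p^r$ and $I\subseteq\{1,\dots,r\}$, put $\gamma_I=\prod_{i\in I}\gamma_i^{u_i}$. The element $\prod_i(1-\gamma_i^{u_i})$ vanishes at every character that occurs in the module. For each of the points $x$ in question we therefore have
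$$\sum_I(-1)^{|I|}\sum_{\delta\in\Delta}\varphi(\delta\gamma_Ix)\in E(K_\infty)_{\rm tor}.\tag{1}$$
The group on the right is finite by Serre's open image theorem [Ser72], since $K_\infty/K$ is abelian.

By Theorem 2.2, there are points $x_1,x_2,\dots$ of strictly increasing conductor for which the $y(x_j)$ are pairwise distinct. Let $N_j$ be the smallest size of an orbit of $x_j$ under one of the groups $\gamma_i^{\mathbb Z_p}$. The stabilisers of the $x_j$ shrink to the identity, so $N_j\to\infty$. Passing to a subsequence, we may assume that $\sum_jN_j^{-1}<\infty$.

We now choose $u$. Let $W\subset X^2$ be a special curve that is finite over both factors, of degrees at most $w$. Fix $\delta,\delta'\in\Delta$ and $I\ne I'$, say with $i\in I'\setminus I$, and consider the condition
$$(\delta\gamma_Ix_j,\ \delta'\gamma_{I'}x_j)\in W.\tag{2}$$
If all coordinates of $u$ other than $u_i$ are fixed, then the first entry is fixed, and (2) leaves at most $w$ possibilities for the second. Hence (2) holds on a set of $u$ of Haar measure at most $w/N_j$.

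By the Borel–Cantelli lemma, almost every $u$ satisfies (2) for only finitely many $j$. There are countably many tuples $(W,\delta,\delta',I,I')$, so we can fix one $u$ that has this property for all of them.

The tuples $(\delta\gamma_Ix_j)_{\delta,I}$ are pairwise distinct CM points of $\prod_IX^\Delta$. Let $Z$ be a component of their Zariski closure that contains infinitely many of them. Then $Z$ is special. By the choice of $u$, no curve in its product decomposition involves two different sets $I$. It follows that $Z=\prod_IZ_I$ with $Z_I\subseteq X^\Delta$.

Define $\Phi\colon X^\Delta\to E$ by $\Phi((z_\delta)_\delta)=\sum_\delta\varphi(z_\delta)$. By (1), the morphism $(z_I)_I\mapsto\sum_I(-1)^{|I|}\Phi(z_I)$ takes finitely many values on a dense subset of $Z$, so it is constant on $Z$. As $Z$ is a product, $\Phi$ is constant on $Z_\emptyset$. Thus infinitely many of the $y(x_j)$ coincide, which is a contradiction. ∎

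## 3 Kolyvagin classes and capitulation

In this section we prove the following result.

**Theorem 3.1.** *Assume Hypothesis 2.1, and assume that $\mathrm{Gal}(F(E[p])/F)$ is not solvable. Let $s\in H^1(K,E[p^k])$ be unramified at all places and trivial at the places dividing $p\mathfrak n$. Then the image of $s$ in $H^1(K,E)$ restricts to zero over a ring class field of $K$.*

The second assumption forces $p\ge5$. Over any solvable extension $F'$ of $F$, the image of $\mathcal G_{F'}$ in $\mathrm{GL}_2(\mathbb F_p)$ is still not solvable. This has three consequences.

- The $\mathcal G_{F'}$-module $E[p]$ is absolutely irreducible, and so $E(F')[p]=0$.
- By Nakayama's lemma, $\mathcal G_{F'}$ spans $\mathrm{End}(T)$ over $\mathbb Z_p$.
- Some element of $\mathcal G_{F'}$ acts on $T$ as $-1$. Indeed, by Dickson's classification the image modulo $p$ meets $\mathrm{SL}_2(\mathbb F_p)$ in a group of even order, which contains $-1$. This element lifts to an involution in the $p$-adic image, and that involution is $-1$.

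### 3.1 An auxiliary abelian variety

Let $\mathfrak X$ be the set of non-trivial finite order characters $\chi$ of $\Gamma$ such that $y(x)_\chi\ne0$ for some admissible $x$. It is stable under Galois conjugation. If $f\in\mathbb Z_p[[\Gamma]]$ vanishes on $\mathfrak X$, then $(\gamma-1)f=0$ for all $\gamma\in\Gamma$ by Theorem 1.5, and so $f=0$.

The elements of $\mathbb Z_p[[\Gamma]]$ whose augmentation is not divisible by $p^k$ form a compact set. There is therefore a finite Galois-stable subset $\mathcal X\subset\mathfrak X$ such that
$$\text{every } f \text{ that vanishes on }\mathcal X\text{ has augmentation divisible by }p^k.\tag{3}$$

Choose admissible points $x_1,\dots,x_t$ such that each $\chi\in\mathcal X$ occurs in some $y(x_i)$. Choose $n$ such that all of them are defined over $H=K[\mathfrak p^n]$. We put $L=H\cap K_\infty$ and $G=\mathrm{Gal}(L/K)$. Let $e\in\mathbb Q[G]$ be the sum of the idempotents of the characters in $\mathcal X$, and set
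$$R=e\,\mathbb Z_p[G],\qquad J=\mathbb Z_p[G]\cap e\,\mathbb Q_p[G].$$

Let $A\subseteq\mathrm{Res}_{L/K}E$ be the image of the endomorphism $|G|e$ (cf. [MRS07]), and let $A^\vee$ be its dual. Then $A$ has good reduction outside $p\mathfrak n$, and $T_pA=T\otimes J$ with the diagonal Galois action. Since $E(L)[p]=0$, neither $A(K)$ nor $A^\vee(K)$ has a point of order $p$.

**Lemma 3.2.** *The diagonal map $E\to\mathrm{Res}_{L/K}E$ sends $E[p^k]$ into $A[p^k]$.*

*Proof.* We must show that $N_G=\sum_{g\in G}g$ lies in $J+p^k\mathbb Z_p[G]$. Consider the perfect pairing on $\mathbb Z_p[G]$ that sends $(a,b)$ to the coefficient of $1$ in $ab$. The saturated submodules $J$ and $\mathfrak a=\ker(\mathbb Z_p[G]\to R)$ are orthogonal complements, and they remain so modulo $p^k$. Pairing with $N_G$ is the augmentation map, which vanishes on $\mathfrak a$ modulo $p^k$ by (3). ∎

Let $s_A\in H^1(K,A[p^k])$ be the image of $s$. It is trivial at the places dividing $p\mathfrak n$ and unramified elsewhere, so it belongs to the $p^k$-Selmer group of $A$. Over a field containing $L$, the diagonal map has a left inverse. *It therefore suffices to show that the image of $s_A$ in $H^1(K,A)$ dies over a ring class field.*

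The variety $A$ is now fixed. None of the constants below depends on the integer $M\geq1$ that we are about to introduce.

### 3.2 Relaxed Selmer groups

Fix a complex conjugation $\tau\in\mathcal G_F$ and put $K_M=L(E[p^M])$. Let $\mathcal P_M$ be the set of primes $\mathfrak l\nmid p\mathfrak n$ of $F$ that are unramified in $K_M$ with Frobenius conjugate to $\tau$. We omit from $\mathcal P_M$ the primes discarded in Proposition 2.3 for $x_1,\dots,x_t$.

A prime $\mathfrak l\in\mathcal P_M$ is inert in $K$ and splits completely in $K_M/K$. Moreover, $p^M$ divides both $N\mathfrak l+1$ and $a_{\mathfrak l}$. For a finite set $\Sigma\subset\mathcal P_M$ and $m\le M$ we define
$$S_m^\Sigma=\ker\Big(H^1(K,A[p^m])\to\prod_{v\notin\Sigma}H^1(K_v,A)\Big).$$

**Lemma 3.3.** *Suppose that no non-zero class in $\mathrm{Sel}_p(A^\vee/K)$ is trivial at all primes in $\Sigma$. Then $S_M^\Sigma$ is a free $\mathbb Z/p^M$-module of order $|A[p^M]|^{|\Sigma|}$.*

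*Proof.* The dual Selmer group of $S_m^\Sigma$ consists of the classes in $\mathrm{Sel}_{p^m}(A^\vee/K)$ that are trivial on $\Sigma$. As $A^\vee(K)[p]=0$, any element of order $p$ in this group comes from a class in $\mathrm{Sel}_p(A^\vee/K)$. That class is again trivial on $\Sigma$, because the local Galois action on $A^\vee[p^m]$ is trivial there. The dual Selmer group therefore vanishes.

We now apply the Greenberg–Wiles formula [NSW08, Thm. 8.7.9]. The factors at the $p$-adic and the complex places cancel. Each prime in $\Sigma$ contributes $|A[p^m]|$, and all other factors equal 1. Hence $|S_m^\Sigma|=|A[p^m]|^{|\Sigma|}$ for all $m\le M$. Freeness follows because $S_M^\Sigma[p]=S_1^\Sigma$. ∎

### 3.3 Derivative classes

For integers $b_1,\dots,b_t$ we put $z(\mathfrak m)=\sum_ib_i\varphi(x_i(\mathfrak m))$. Let $\psi\colon\mathrm{Res}_{H/K}E\to A$ be the trace to $L$ followed by $|G|e$.

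We choose the $b_i$ outside finitely many proper subspaces, so that the point $z_A=\psi(z(1))\in A(K)$ has non-zero $\chi$-component for every $\chi\in\mathcal X$. We also take each $b_i$ to be divisible by the orders of the geometric component groups of $E$ at all places of $H$.

For $\mathfrak l\in\mathcal P_M$, fix a generator $\sigma_{\mathfrak l}$ of $G_{\mathfrak l}$. Given a place of $\overline F$ above $\mathfrak l$, we write $\mathrm{Fr}_{\mathfrak l}\in\mathcal G_F$ for a Frobenius element and $\tilde\sigma_{\mathfrak l}$ for a lift of $\sigma_{\mathfrak l}$ to the inertia group. A class in $H^1(K,A[p^M])$ restricts to a homomorphism on $\mathcal G_{K_M}$, so it can be evaluated at $\mathrm{Fr}_{\mathfrak l}^2$ and at $\tilde\sigma_{\mathfrak l}$.

The next result is due to Kolyvagin. We follow the calculation in [Gro91].

**Proposition 3.4.** *For each squarefree product $\mathfrak m$ of primes in $\mathcal P_M$ there is a class $\kappa(\mathfrak m)\in H^1(K,A[p^M])$ with the following properties.*

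*(a) The class $\kappa(1)$ is the Kummer image of $z_A$.*

*(b) The image of $\kappa(\mathfrak m)$ in $H^1(K,A)$ dies over $K[\mathfrak p^n\mathfrak m]$, and it is locally trivial at all $v\nmid\mathfrak m$.*

*(c) If $\mathfrak l\nmid\mathfrak m$, then $\kappa(\mathfrak m\mathfrak l)(\tilde\sigma_{\mathfrak l})=(\mathrm{Fr}_{\mathfrak l}\otimes1)\,\kappa(\mathfrak m)(\mathrm{Fr}_{\mathfrak l}^2)$ in $E[p^M]\otimes J$.*

*Proof.* Put $D_{\mathfrak l}=\sum_{i=1}^{N\mathfrak l}i\sigma_{\mathfrak l}^i$, so that
$$(\sigma_{\mathfrak l}-1)D_{\mathfrak l}=N\mathfrak l+1-\sum_{\sigma\in G_{\mathfrak l}}\sigma .$$
By Proposition 2.3(a), the point $P_{\mathfrak m}=\big(\prod_{\mathfrak l\mid\mathfrak m}D_{\mathfrak l}\big)z(\mathfrak m)$ is $\mathcal G_H$-invariant modulo $p^ME(K[\mathfrak p^n\mathfrak m])$. Choose a point $P'$ with $p^MP'=P_{\mathfrak m}$. We define $\kappa_H(\mathfrak m)\in H^1(H,E[p^M])$ by the cocycle
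$$g\mapsto(g-1)P'-\frac{(g-1)P_{\mathfrak m}}{p^M},$$
where the last term is the unique $p^M$-th root in $E(K[\mathfrak p^n\mathfrak m])$. We let $\kappa(\mathfrak m)$ be its image under Shapiro's isomorphism followed by $\psi$. Claim (a) is then clear.

The image of $\kappa_H(\mathfrak m)$ in $H^1(H,E)$ dies over $K[\mathfrak p^n\mathfrak m]$, which is unramified over $H$ outside $\mathfrak m$. Unramified local classes are killed by the order of the component group [Mil06, Prop. I.3.8]. Claim (b) therefore follows from our choice of the $b_i$.

For (c), we reduce at the chosen place above $\mathfrak l$. Reduction is injective on $E[p^M]$. Write $\mathrm{Fr}=\mathrm{Fr}_{\mathfrak l}$, and write $\bar P$ for the reduction of $P_{\mathfrak m}$, which is fixed by $\mathrm{Fr}^2$. Inertia acts trivially on reductions, so Proposition 2.3 gives
$$\kappa_H(\mathfrak m\mathfrak l)(\tilde\sigma_{\mathfrak l})\equiv\Big(\frac{a_{\mathfrak l}}{p^M}-\frac{N\mathfrak l+1}{p^M}\,\mathrm{Fr}\Big)\bar P .$$
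On the reduced curve we have $\mathrm{Fr}^2-1=a_{\mathfrak l}\mathrm{Fr}-(N\mathfrak l+1)$, and hence
$$\kappa_H(\mathfrak m)(\mathrm{Fr}^2)\equiv\Big(\frac{a_{\mathfrak l}}{p^M}\,\mathrm{Fr}-\frac{N\mathfrak l+1}{p^M}\Big)\bar P .$$
The first expression is the image of the second under $\mathrm{Fr}$.

The same calculation applies to all $\mathrm{Gal}(H/K)$-conjugates of these classes. These conjugates are the coordinates of the Shapiro classes on $\mathcal G_H$. Since $\psi$ acts only on the second factor of $E[p^M]\otimes\mathbb Z[\mathrm{Gal}(H/K)]$, claim (c) follows. ∎

### 3.4 The choice of auxiliary primes

We begin with an algebraic lemma.

**Lemma 3.5.** *For all $m\geq1$ and $c\geq 0$ there is a constant $c'$ with the following property. Let $U\subseteq\mathrm M_m(J)$ be a $\mathbb Z_p$-submodule with $RU\supseteq p^c\mathrm M_m(J)$, and let $b_0\in\mathrm M_m(J)$. Then $b_0+pU$ contains a matrix whose rows generate an $R$-module containing $p^{c'}J^m$.*

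*Proof.* Let $r$ be the $\mathbb Z_p$-rank of $\mathrm M_m(J)$, so that $U$ has generators $b_1,\dots,b_r$. By Nakayama's lemma, the condition $\sum_{i\geq1} Rb_i\supseteq p^c\mathrm M_m(J)$ depends only on the $b_i$ modulo $p^{c+1}$. The tuples $(b_0,\dots,b_r)$ that satisfy it therefore form a compact set.

Fix such a tuple. For each $\chi\in\mathcal X$, the matrices $\chi(b_1),\dots,\chi(b_r)$ span $\mathrm M_m(\overline{\mathbb Q}_p)$. Thus $\det\chi(b_0+p\sum_it_ib_i)$ is a non-zero polynomial in $t_1,\dots,t_r$. Choose a point of $\mathbb Z_p^r$ at which none of these polynomials vanishes.

The rows of the resulting matrix generate a submodule of finite index in $J^m$, which contains $p^{c'}J^m$ for some $c'$. The same point and the same $c'$ work for every tuple that is congruent to ours modulo $p^{c'+1}$. The lemma now follows by compactness. ∎

Put $\mathcal A=\mathrm{End}(T)\otimes\mathbb Z_p[G]$. The natural map $\mathbb Z_p[\mathcal G_K]\to\mathcal A$ is surjective, because $\mathcal G_L$ spans $\mathrm{End}(T)\otimes1$. Conjugation by $\tau$ induces the involution $\mathrm{Ad}(\tau)\otimes\iota$ of $\mathcal A$. The modules $A[p^M]$ and $A^\vee[p]$ are $\mathcal A$-modules.

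Fix a basis $e_+,e_-$ of $T$ with $\tau e_\pm=\pm e_\pm$. This identifies $A[p^M]^m$ with the $m\times2$ matrices over $J/p^M$. For $m\in\{1,2\}$ we use the following terms.

- An element of $A[p^M]^m$ is *$c$-regular* if the rows of its left $m\times m$ block generate an $R$-module containing $p^c(J/p^M)^m$.
- A tuple $u\in H^1(K,A[p^M])^m$ is *$c$-independent* if the $\mathcal A$-module $u(\mathcal G_{K_M})$ contains $p^cA[p^M]^m$.

**Proposition 3.6.** *For every $c$ there is a constant $c'$ such that the following holds for all $M$. Let $u$ be $c$-independent and let $w\in H^1(K,A^\vee[p])$. Then there are infinitely many $\mathfrak l\in\mathcal P_M$ with the following properties.*

*(a) The tuple $u$ is unramified at $\mathfrak l$, and $u(\mathrm{Fr}_{\mathfrak l}^2)$ is $c'$-regular for a suitable place above $\mathfrak l$.*

*(b) If $w\ne0$, then $w$ is non-trivial at $\mathfrak l$.*

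*Proof.* Let $\Omega$ be the Galois closure over $F$ of the extension of $K_M$ cut out by $u$ and $w$. The group $\mathcal N=\mathrm{Gal}(\Omega/K_M)$ embeds in a direct sum of copies of $A[p^M]$, of $A^\vee[p]$ and of their $\tau$-conjugates. It is therefore an $\mathcal A$-module on which $\tau$ acts semilinearly, and the maps $u$ and $w$ are $\mathcal A$-linear on it. We write $\mathcal N=\mathcal N^+\oplus\mathcal N^-$ for its decomposition under $\tau$.

The group $\mathrm{Gal}(K_M/K)$ has a central element that acts on $A^\vee[p]$ as $-1$. Hence $H^1(K_M/K,A^\vee[p])=0$, and so $w(\mathcal N)\ne0$ if $w\ne0$.

The element of $\mathcal A$ that exchanges $e_+$ and $e_-$ also exchanges $\mathcal N^+$ and $\mathcal N^-$. If $w\neq0$, we can therefore choose $g_0\in\mathcal N^+$ with $w(g_0)\ne0$. If $w=0$, we take $g_0=0$.

Each $\chi\in\mathcal X$ is non-trivial of odd order, so $\chi\ne\chi^{-1}$. We can thus fix $\theta\in\mathbb Z_p[G]$ with $\iota(\theta)=-\theta$ and $\chi(\theta)\ne0$ for all $\chi\in\mathcal X$. We also fix $a$ with $p^aR\subseteq\theta R$. Since $\theta\mathcal N^-\subseteq\mathcal N^+$, we have
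$$R\cdot u(\mathcal N^+)\supseteq\theta\,u(\mathcal N)\supseteq p^{a+c}A[p^M]^m .$$

Apply Lemma 3.5, taking for $U$ the preimage in $\mathrm M_m(J)$ of the left blocks of $u(\mathcal N^+)$ and for $b_0$ a lift of the left block of $u(g_0)$. We obtain $g\in g_0+p\mathcal N^+$ such that $u(g)$ is $c'$-regular, with $c'$ independent of $M$. Moreover, $w(g)=w(g_0)$.

By Chebotarev's theorem, infinitely many primes $\mathfrak l$ have Frobenius $\tau\cdot(g/2)$ in $\mathrm{Gal}(\Omega/F)$. All but finitely many of them lie in $\mathcal P_M$, and they satisfy $\mathrm{Fr}_{\mathfrak l}^2=g$. ∎

### 3.5 The proof of Theorem 3.1

*Step 1: the class $\kappa(1)$ is $c_0$-independent for some constant $c_0$.* Restrict the Kummer class of $z_A$ in $H^1(K,T\otimes J)$ to the field $\bigcup_MK_M$. The image of the resulting homomorphism is an $\mathcal A$-submodule. It therefore has the form $T\otimes J'$ for an $R$-submodule $J'\subseteq J$.

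Suppose that $J'$ has infinite index. Then it is killed by some non-zero $r\in R$. The restriction map is injective, again because of the central element $-1$. Hence $rz_A=0$ in $A(K)\otimes\mathbb Z_p$, which contradicts the choice of $z_A$. It follows that $J'\supseteq p^{c_0}J$ for some $c_0$, as required.

*Step 2: a second class.* By Proposition 3.6, there are a constant $c_1$ and a prime $\mathfrak l_0\in\mathcal P_M$ such that $\kappa(1)(\mathrm{Fr}_{\mathfrak l_0}^2)$ is $c_1$-regular. By Proposition 3.4(c), the $\mathcal A$-module generated by $\kappa(\mathfrak l_0)(\tilde\sigma_{\mathfrak l_0})$ contains $p^{c_1}A[p^M]$. On the other hand, $\kappa(1)(\tilde\sigma_{\mathfrak l_0})=0$.

The image of $\mathcal G_{K_M}$ under $u=(\kappa(1),\kappa(\mathfrak l_0))$ therefore contains $0\times p^{c_1}A[p^M]$. Together with Step 1, this shows that $u$ is $(c_0+c_1)$-independent.

*Step 3: the set $\Sigma$.* Let $h$ be the order of $\mathrm{Sel}_p(A^\vee/K)$. We apply Proposition 3.6 to $u$ and to each element $w$ of this group. This gives a constant $c_2$ and a set $\Sigma'\subset\mathcal P_M\setminus\{\mathfrak l_0\}$ of $h$ primes such that
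$$R\,\kappa(1)(\mathrm{Fr}_{\mathfrak l}^2)+R\,\kappa(\mathfrak l_0)(\mathrm{Fr}_{\mathfrak l}^2)\supseteq p^{c_2}A[p^M]\qquad\text{for all }\mathfrak l\in\Sigma'.\tag{4}$$
By construction, the set $\Sigma=\Sigma'\cup\{\mathfrak l_0\}$ satisfies the assumption of Lemma 3.3.

*Step 4: counting.* Let $\mathcal C\subseteq S_M^\Sigma$ be the $R$-module generated by $\kappa(1)$, by $\kappa(\mathfrak l_0)$, and by the classes $\kappa(\mathfrak l)$ and $\kappa(\mathfrak l_0\mathfrak l)$ for $\mathfrak l\in\Sigma'$. Consider the map
$$\partial\colon\mathcal C\to A[p^M]^{\Sigma'},\qquad\kappa\mapsto(\kappa(\tilde\sigma_{\mathfrak l}))_{\mathfrak l\in\Sigma'}.$$
By Proposition 3.4 and (4), its image contains $p^{c_2}A[p^M]^{\Sigma'}$. Its kernel contains $R\kappa(1)+R\kappa(\mathfrak l_0)$, which has order at least $|p^{c_2}A[p^M]|$ by (4). Hence
$$|\mathcal C|\ge|p^{c_2}A[p^M]|^{h+1}.$$
By Lemma 3.3, the index of $\mathcal C$ in $S_M^\Sigma$ divides $p^{c_3}$, where $c_3=2c_2(h+1)\dim A$.

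The constant $c_3$ does not depend on $M$, so we may take $M=k+c_3$. As $S_M^\Sigma$ is free, we obtain
$$s_A\in S_M^\Sigma[p^k]=p^{c_3}S_M^\Sigma\subseteq\mathcal C .$$
The ring $R$ acts on $\mathcal C$ through endomorphisms of $A$. By Proposition 3.4(b), the image of $\mathcal C$ in $H^1(K,A)$ therefore dies over the ring class field of conductor $\mathfrak p^n\prod_{\mathfrak l\in\Sigma}\mathfrak l$. By §3.1, this proves Theorem 3.1. ∎

## 4 The proof of Theorem 1.3

The group $H^1(F,E)$ is torsion, so it suffices to treat a class $\xi$ of prime power order $p^k$. We lift $\xi$ to a class $s\in H^1(F,E[p^k])$.

If $F(E[p])/F$ is solvable, then so is $F(E[p^k])/F$, and $s$ dies over an abelian extension of $F(E[p^k])$. We may therefore assume that $F(E[p])/F$ is not solvable. Then $p\ge5$ and $E$ has no complex multiplication. This assumption persists over every solvable extension of $F$.

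Let $S$ be the set of finite places that divide $p\mathfrak n$ or at which $s$ is ramified. For each $v\in S$, choose a finite Galois extension of $F_v$ over which $s$ is trivial and $E$ is semistable. By [CHT08, Lem. 4.1.2], any finitely many local Galois extensions are the completions of a solvable Galois extension. We obtain such an extension $\tilde F/F$ that has the chosen completions at $S$ and in which all infinite places remain real.

*The case of odd degree.* Let $F'$ be the fixed field of a Sylow 2-subgroup of $\mathrm{Gal}(\tilde F/F)$. Then $F'$ is totally real of odd degree. Since $\tilde F/F'$ is a Galois 2-extension and $p$ is odd, $s$ is trivial at all places of $F'$ above $S$. We take $\mathfrak n^-=1$, and we let $\mathfrak p$ be any prime of $F'$ above $p$.

*The case of even degree.* Let $F'$ be the compositum of $\tilde F$ with a totally real quadratic extension of $F$ in which some prime above $p$ splits. Then $F'$ has even degree and at least two primes above $p$. Since $j(E)$ is not integral, $E$ has multiplicative reduction at some prime $\mathfrak n^-$ of $F'$. We choose a prime $\mathfrak p\ne\mathfrak n^-$ of $F'$ above $p$.

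In both cases, weak approximation gives a CM extension $K/F'$ for which Hypothesis 2.1 holds over $F'$. The restriction of $s$ to $K$ satisfies the assumptions of Theorem 3.1. Hence $\xi$ dies over a ring class field of $K$, and this field is a solvable extension of $F$. ∎

## A Modularity of elliptic curves

**Statement of the main result.** In §2.1 we used the following theorem.

**Theorem A.1.** *Every elliptic curve over a totally real field is modular.*

We use this result only as a tool and claim no priority for it. Passing modularity along congruences between cyclic covers is an idea of Darmon [Dar99], which extends Wiles's switch of primes. To the best of our recollection, a switch of the kind used below also underlies recent work on modularity, such as [Ope26] for imaginary quadratic fields. We give a proof because we have no verified reference for the totally real case.

We rely on three published results, in each of which $F$ is totally real.

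- **(M1)** [FLS15, Thm. 3]. An elliptic curve $E/F$ is modular if $E[5]$ is absolutely irreducible over $F(\mu_5)$.
- **(M2)** [BD14, Thm. 3.2.2]. Let $\ell\ne5$ be an odd prime. Let $\rho\colon\mathcal G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_\ell)$ be finitely ramified with cyclotomic determinant, and potentially semistable with Hodge–Tate weights $0,1$ above $\ell$. If $\bar\rho$ is modular and irreducible over $F(\mu_\ell)$, then $\rho$ is modular.
- **(M3)** [Lan80]. Modularity of an elliptic curve descends along totally real abelian extensions.

**The proof of Theorem A.1.** We may assume that $E$ has no complex multiplication. By [Ser72], we can fix a prime $p\ge7$ such that the Galois image on $E[p]$ contains $\mathrm{SL}_2(\mathbb F_p)$. Put $N=3p$, let $\zeta$ be a primitive $N$-th root of unity, and set $F'=F(\zeta+\zeta^{-1})$.

*Step 1: a family of dihedral covers.* Let $P\in E\setminus E[2N]$, and put $t=x(P)$ and $Q=NP$. Let $h$ be the function on $E$ with $h(O)=1$ and divisor
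$$(Q)-(-Q)-N(P)+N(-P).$$
Composing with $[-1]$ changes $h$ into $h^{-1}$, and so does replacing $P$ by $-P$. Thus $h+h^{-1}\in F(t,x)$.

Choose $u$ with $u^N=h$. The Galois group over $F'(t,x)$ permutes the elements $\zeta^ju+\zeta^{-j}u^{-1}$ through maps of the form $j\mapsto\pm j+b$. These maps form the dihedral group $D$ of order $2N$, and all of them occur geometrically.

We obtain a family, parametrised by $t$, of geometrically connected $D$-covers $Y\to\mathbb P^1$ over $F'$. The quotient of $Y$ by the rotation subgroup $C_N$ is a quadratic twist $E^*$ of $E$. The inertia groups have order 2 at the four branch points of $E\to\mathbb P^1$. The only other branch point is $x_0=x(Q)$, where the inertia group is $C_N$.

For a character $\chi\ne1$ of $C_N$ and a prime $\ell$, we put
$$V_\ell(\chi)=\big(V_\ell\,\mathrm{Jac}(Y)\otimes\mathrm{Ind}_{C_N}^D\chi\big)^D .$$
By the Riemann–Hurwitz formula, this space has dimension $-4+4\cdot1+2=2$. It belongs to a factor of the Jacobian of the quotient of $Y$ by a reflection, and this factor has real multiplication by $\mathbb Q(\chi)^+$.

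For $t\in F'$, the $V_\ell(\chi)$ therefore form a compatible system of representations of the kind considered in (M2). Fix characters $\chi_3$ and $\chi_p$ of orders $3$ and $p$. The system $V_\ell(\chi_3)$ belongs to an elliptic curve $E'$.

*Step 2: congruences.* Fix $t\in F'$, and let $v$ be a place of $F'$ outside a finite set, with residue field $\mathbb F_q$. For any character $\chi$ of $C_N$, put
$$\Theta_v(\chi)=-\sum_{x\in\mathbb P^1(\mathbb F_q),\ x\ne x_0}\mathrm{tr}\big(\mathrm{Fr}_x\mid(\mathrm{Ind}\,\chi)^{I_x}\big),$$
where $I_x$ is the inertia group at $x$. An unramified point contributes either $0$ or $\chi(g)+\chi(g)^{-1}$ to the sum, for some $g\in C_N$. A ramified point contributes $1$, because a reflection generates its own normaliser in $D$. Congruent characters therefore give congruent values of $\Theta_v$.

If $\chi\ne1$, then the Lefschetz trace formula shows that $\Theta_v(\chi)$ is the trace of Frobenius on $V_\ell(\chi)$.

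For $\chi=1$, let $\eta=\pm1$ be the image of $\mathrm{Fr}_{x_0}$ in $D/C_N$. Counting points on $E^*$ gives
$$\Theta_v(1)=a_v(E^*)-q+\eta .$$
Frobenius acts on the tame inertia group $C_N$ both by $q$ and by $\eta$. Hence $q\equiv\eta$ modulo $N$, and so $\Theta_v(1)\equiv a_v(E^*)$ modulo $N$.

By the theorems of Chebotarev and Brauer–Nesbitt, we obtain isomorphisms of semisimplified reductions
$$\bar V_p(\chi_3)\cong\bar V_p(\chi_3\chi_p),\qquad\bar V_3(\chi_3\chi_p)\cong\bar V_3(\chi_p),\qquad\bar V_p(\chi_p)\cong E^*[p]\otimes\overline{\mathbb F}_p.\tag{5}$$

*Step 3: monodromy.* Let $\chi$ have order $n>1$, and let $\ell\nmid 2n$. We claim that the geometric monodromy group of the family acts irreducibly on $\bar V_\ell(\chi)$.

We work over $\mathbb C$ and translate by $Q$, so that $Y\to E$ is branched at $O$ and at $2NP$. Up to duality, $V_\ell(\chi)$ is then $H^1(\pi,\chi)$, where $\pi=\pi_1(E\setminus\{O,2NP\})$.

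Let $\Pi$ be the group of mapping classes obtained by pushing the second puncture around $E\setminus\{O\}$. The map $P\mapsto2NP$ is an abelian covering of $E\setminus\{O\}$. Hence every element of $[\Pi,\Pi]$ is realised by a loop in our family. Its monodromy is its natural action on $H^1(\pi,\chi)$, up to a root of unity.

The group $\pi$ has free generators $a,b,c$, where $c$ is a loop around $2NP$ and $c^{-1}a^{-1}bab^{-1}$ is a loop around $O$. Consider the automorphisms
$$\alpha\colon(a,b,c)\mapsto(a,\,acba^{-1},\,c),\qquad\beta\colon(a,b,c)\mapsto(b^{-1}acb,\,b,\,c).$$
They preserve the conjugacy classes of both loops, and they become inner modulo $c$. By the Dehn–Nielsen–Baer theorem and the Birman exact sequence [FM12], they lie in $\Pi$.

The value $\chi(c)$ has exact order $n$. After applying powers of $\alpha$ and $\beta$ to the generators, we may therefore assume that $\chi(a)=\chi(b)=1$.

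Every class in $H^1(\pi,\chi)$ contains a unique cocycle $f$ with $f(c)=0$, and we use $(f(a),f(b))$ as coordinates. We have
$$\alpha^n(b)=(ac)^nba^{-n},\qquad\beta^n(a)=b^{-n}a(cb)^n .$$
Since $1+\chi(c)+\dots+\chi(c)^{n-1}=0$, it follows that
$$f(\alpha^nb)=f(b)-nf(a),\qquad f(\beta^na)=f(a)-nf(b).$$
Modulo $\ell$, the elements $\alpha^n$ and $\beta^n$ thus generate $\mathrm{SL}_2(\mathbb F_\ell)$. The commutator subgroup of this group is absolutely irreducible for every odd $\ell$. This proves the claim.

*Step 4: conclusion.* By Step 3 and Hilbert's irreducibility theorem, we can choose $t\in F'$ such that $\bar V_5(\chi_3)$, $\bar V_p(\chi_3)$ and $\bar V_3(\chi_p)$ are irreducible over $F'(\mu_{15p})$. The module $E^*[p]$ is absolutely irreducible over the same field, because $\mathrm{SL}_2(\mathbb F_p)$ is perfect.

The curve $E'$ is modular by (M1). We now apply (M2) to the three isomorphisms in (5) in turn. This shows that the systems $V_\ell(\chi_3\chi_p)$ and $V_\ell(\chi_p)$ are modular, and then that $E^*$ is modular. Twisting back and applying (M3), we conclude that $E$ is modular over $F$. ∎

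## References

[BD14] C. Breuil, F. Diamond. *Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caractères galoisiens*. Ann. Sci. Éc. Norm. Supér. 47 (2014).

[CHT08] L. Clozel, M. Harris, R. Taylor. *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations*. Publ. Math. IHÉS 108 (2008).

[Cla06] P. L. Clark. *Abelian points on algebraic curves*. arXiv:math/0604263.

[Cor02] C. Cornut. *Non-trivialité des points de Heegner*. C. R. Math. Acad. Sci. Paris 334 (2002).

[CV07] C. Cornut, V. Vatsal. *Nontriviality of Rankin–Selberg $L$-functions and CM points*. In: $L$-functions and Galois representations, LMS Lecture Note Ser. 320 (2007).

[ÇW08] M. Çiperiani, A. Wiles. *Solvable points on genus one curves*. Duke Math. J. 142 (2008).

[Dar99] H. Darmon. *Modularity of fibres in rigid local systems*. Ann. of Math. 149 (1999).

[Edi05] B. Edixhoven. *Special points on products of modular curves*. Duke Math. J. 126 (2005).

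[FLS15] N. Freitas, B. V. Le Hung, S. Siksek. *Elliptic curves over real quadratic fields are modular*. Invent. Math. 201 (2015).

[FM12] B. Farb, D. Margalit. *A primer on mapping class groups*. Princeton Univ. Press, 2012.

[Gro91] B. H. Gross. *Kolyvagin's work on modular elliptic curves*. In: $L$-functions and arithmetic, LMS Lecture Note Ser. 153 (1991).

[Kim26] C.-H. Kim. *On the arithmetic of Tate–Shafarevich groups via Kolyvagin's conjecture*. arXiv:2609.15328.

[Kol90] V. A. Kolyvagin. *Euler systems*. In: The Grothendieck Festschrift II, Birkhäuser, 1990.

[Lan80] R. P. Langlands. *Base change for GL(2)*. Ann. of Math. Stud. 96, 1980.

[Mil06] J. S. Milne. *Arithmetic duality theorems*. 2nd ed., 2006.

[Mon81] P. Monsky. *On $p$-adic power series*. Math. Ann. 255 (1981).

[MRS07] B. Mazur, K. Rubin, A. Silverberg. *Twisting commutative algebraic groups*. J. Algebra 314 (2007).

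[Nek07] J. Nekovář. *The Euler system method for CM points on Shimura curves*. In: $L$-functions and Galois representations, LMS Lecture Note Ser. 320 (2007).

[NSW08] J. Neukirch, A. Schmidt, K. Wingberg. *Cohomology of number fields*. 2nd ed., Springer, 2008.

[Ope26] OpenAI. *Modularity of elliptic curves over imaginary quadratic fields*. Preprint, github.com/openai/math, 2026.

[Pál04] A. Pál. *Solvable points on projective algebraic curves*. Canad. J. Math. 56 (2004).

[Pál12] A. Pál. *Solvable points on genus one curves over local fields*. arXiv:1202.2548.

[PST21] J. Pila, A. Shankar, J. Tsimerman. *Canonical heights on Shimura varieties and the André–Oort conjecture*. With an appendix by H. Esnault and M. Groechenig. arXiv:2109.08788.

[Ser72] J.-P. Serre. *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*. Invent. Math. 15 (1972).

[Tsi18] J. Tsimerman. *The André–Oort conjecture for $\mathcal A_g$*. Ann. of Math. 187 (2018).

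[Woo15] T. D. Wooley. *Solvable points on smooth projective varieties*. arXiv:1501.01789.

[Zha01] S.-W. Zhang. *Heights of Heegner points on Shimura curves*. Ann. of Math. 153 (2001).
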